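# On the separation of infinitely near points by adjoint linear systems

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Let $L$ be an ample line bundle on a smooth complex projective variety $M$ of dimension $n\ge2$, and let $K$ be the canonical bundle. This note concerns the second of the following two conjectures of Fujita (see [F]).

(0.1) **Conjecture A.** *$K+tL$ is spanned for $t\ge n+1$.*

(0.2) **Conjecture B.** *$K+tL$ is very ample for $t\ge n+2$.*

We first recall what is known.

(0.3) *Fact. Conjecture A is true.*

This is proved in the recent preprint [O], after the bounds of Angehrn–Siu [AS], Helmke [He], Ghidelli–Lacini [GL] and Han [Ha].

(0.4) *Fact. Conjecture B is true for $n=2$* (Reider [R]).

(0.5) *Fact. $|K+tL|$ separates distinct points once $t$ exceeds a number depending only on $n$.*

For threefolds, $t\ge6$ suffices by [F]. For general $n$ see [AS] and [Ha].

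(0.6) Infinitely near points were left open in [F], and much less is known about them. Uniform bounds are available at a general point of $M$ ([EKL]), or after replacing $K$ by $2K$ ([D], [S]). For threefolds there is a result conditional on an inequality for third Chern characters ([BBMT]). For $n\ge3$ we know of no unconditional result in the literature, with $t$ depending only on $n$, on the derivatives of sections of $K+tL$ at an arbitrary point.

We show that, at every point, the adjoint system has at least as many independent jets as there are on a surface.

(0.7) **Theorem.** *Let $x$ be any point of $M$.*

1) *If $t>n(3\log n+2)$, then $|K+tL|$ has two members which are smooth at $x$ and meet transversally there. Thus the morphism defined by $|K+tL|$ has rank at least two everywhere.*

2) *If $n=3$, the same holds for $t\ge6$. Thus $|K+tL|$ separates $x$ from all its infinitely near points with at most one exception.*

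3) *If $s\ge1$ and $t>(n+s)\binom{n+s-1}{s}$, then the $s$-jets at $x$ of the sections of $K+tL$ form a space of dimension at least $\binom{s+2}{2}$.*

This falls short of Conjecture B. The bounds exceed $n+2$, and even for threefolds we cannot exclude the last tangent direction. Example (2.10) shows where the method stops.

(0.8) The proof cuts down the support of a jump of multiplier ideals, following the scheme used by Helmke [He] for log canonical centers. Lemma (1.5) adapts his multiplicity estimate by means of the usual proof of Skoda's theorem. The difficulty is that derivatives are seen only beyond the log canonical threshold, where the support of a jump may be arbitrarily singular.

The new ingredient is a stopping rule. We increase the singularities only as long as the multiplier ideal and the jets of global sections together span all jets. If there are few global jets, Macaulay's theorem then bounds the number of generators of the multiplier ideal, and this bounds the multiplicity of the support.

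## §1. Preliminaries

(1.1) *Notation.* We fix $x\in M$, with local ring $\mathcal O$ and ideal $\mathfrak m$. We use formal sums $\Phi=\Delta+\sum c_i[\mathfrak a_i]$, where $\Delta$ is an effective $\mathbb Q$-divisor, the $\mathfrak a_i$ are nonzero ideal sheaves, and $c_i\ge0$.

The multiplier ideal $J(\Phi)$ is defined by the conditions
$$v(f)+a(v)>v(\Phi),$$
where $v$ runs through the prime divisors over $M$ and $a(v)$ is the log discrepancy. We put $J^-(\Phi)=J((1-\epsilon)\Phi)$ for $0<\epsilon\ll1$. It is defined by the same conditions with $\ge$.

We write $\Phi'\ge\Phi$ if $v(\Phi')\ge v(\Phi)$ for all $v$. For $\epsilon>0$ small enough, depending on $\Phi$, we have
$$\Phi'\ge(1-\epsilon)\Phi\ \Longrightarrow\ J^-(\Phi')\subset J^-(\Phi).\tag{$*$}$$

The following results are used. For a), b), c) see [L; Chapter 9].

a) *Local vanishing.* On a log resolution $\pi:Y\to M$ of $\Phi$, the sheaf $\mathcal O_Y(K_{Y/M}-\lfloor\pi^*\Phi\rfloor)$ has direct image $J(\Phi)$ and no higher direct images.

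b) *Nadel vanishing.* If $A$ is a line bundle and $A-K-\Delta$ is ample, then $H^1(M,A\otimes J(\Delta))=0$.

c) If $G$ is a general member of a linear system with base ideal $\mathfrak a$, then $J(\Delta+cG)=J(\Delta+c[\mathfrak a])$ for $0\le c<1$, and likewise for $J^-$.

d) *Summation formula* (Mustață, Takagi; in this form [JM]):
$$J(\Delta+c[\mathfrak a+\mathfrak b])=\sum_{\alpha+\beta=c}J(\Delta+\alpha[\mathfrak a]+\beta[\mathfrak b]).$$

e) *Kollár vanishing* ([K; 10.19]). Let $h:E\to C$ be a surjection of smooth projective varieties. Let $N$ be a line bundle with $N\equiv K_E+B+h^*P$, where $P$ is an ample $\mathbb Q$-divisor and $B$ is a simple normal crossing $\mathbb Q$-divisor with coefficients in $[0,1)$. Then $H^i(C,h_*N)=0$ for $i>0$.

(1.2) **Lemma.** *Let $J\subset\mathcal O$ be an ideal with $\dim\mathcal O/(J+\mathfrak m^{s+1})<\binom{s+2}2$. Then $J$ is generated by $\binom{n+s-1}{s}$ elements.*

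*Proof.* Let $I\subset R=\mathbb C[z_1,\dots,z_n]$ be the ideal of initial forms of $J$. Lifts of homogeneous generators of $I$ generate $J$, so it suffices to count the generators of $I$.

Put $h(j)=\dim R_j/I_j$. By assumption $\sum_{j\le s}h(j)<\sum_{j\le s}(j+1)$. Hence $h(k)\le k$ for some $k\le s$. If $k=0$ then $J=\mathcal O$, so let $k\ge1$.

The number of minimal generators of degree $j$ is $\dim I_j-\dim R_1I_{j-1}\le\dim I_j-\dim I_{j-1}$. So at most $\dim I_k$ of them have degree $\le k$.

By Macaulay's theorem ([BH; 4.2.10]), if $V\subset R_j$ has codimension $h\le j$, then $R_1V$ has codimension at most $h$ in $R_{j+1}$. By induction, $h(j)$ is non-increasing for $j\ge k$, and there are at most $h(j)-h(j+1)$ minimal generators of degree $j+1$. The total is therefore at most $\dim I_k+h(k)=\dim R_k\le\dim R_s$. ∎

(1.3) We call an effective $\mathbb Q$-divisor $\Delta$ *simple* if it is given with a log resolution $\pi:Y\to M$ of $\Delta$ and $\mathfrak m$ on which exactly one component $E$ of $\pi^*\Delta$ has an integral coefficient. We call $W=\pi(E)$ its *center*. The pair $(M,\Delta)$ need not be log canonical.

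Write $\mathfrak m\mathcal O_Y=\mathcal O_Y(-Z)$ and $N=K_{Y/M}-\lfloor\pi^*\Delta\rfloor+E$. Then
$$J^-(\Delta)=\pi_*\mathcal O_Y(N),\qquad J(\Delta)=\pi_*\mathcal O_Y(N-E).$$
Apply a) to $(1-\epsilon)\Delta+j[\mathfrak m]$ and to $\Delta+j[\mathfrak m]$. This gives
$$R^i\pi_*\mathcal O_E(N-jZ)=0\qquad(i>0,\ j\ge0),$$
and
$$S:=J^-(\Delta)/J(\Delta)=\pi_*\mathcal O_E(N).$$
In particular $S$ is a torsion free $\mathcal O_W$-module.

(1.4) **Lemma.** *Let $L$ be an ample $\mathbb Q$-divisor, let $\Delta\equiv cL$ be effective with $J^-(\Delta)\ne J(\Delta)$, and let $\epsilon>0$. Then there are simple divisors $\Delta_j\equiv c_jL$ $(1\le j\le l)$ with $\Delta_j\ge(1-\epsilon)\Delta$ and $c_j<c+\epsilon$ such that*
$$J^-(\Delta_1)=J^-(\Delta),\qquad J^-(\Delta_{j+1})=J(\Delta_j),\qquad J(\Delta_l)=J(\Delta).$$

*Proof.* This is the standard perturbation. Take a log resolution $\pi$ of $\Delta$ and $\mathfrak m$. Write $\pi^*\Delta=\sum m_iE_i$, including all exceptional divisors among the $E_i$.

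Choose rational $\gamma_i>0$ such that $\pi^*L-\sum\gamma_iE_i$ is ample and the ratios $\gamma_i/m_i$, for $m_i$ a positive integer, are distinct. Call these ratios $u_1>\dots>u_l$. A general effective $\mathbb Q$-divisor $H\sim_{\mathbb Q}\pi^*L-\sum\gamma_iE_i$ gives an effective $B\equiv L$ with $\pi^*B=\sum\gamma_iE_i+H$ having simple normal crossings.

For a small rational $\eta>0$ put $\Delta_j=(1-\eta u_j)\Delta+\eta B$. The coefficient of $E_i$ in $\pi^*\Delta_j$ is $m_i+\eta(\gamma_i-u_jm_i)$, and those of $\eta H$ lie in $(0,1)$. The assertions follow by comparing integral parts. ∎

(1.5) **Lemma.** *Let $\Delta$ be simple, with $S_x\ne0$ and $d=\dim W\ge1$.*

1) *If $S_x$ is generated by $r$ elements, then $\operatorname{mult}_xW\le r\binom{n-1}{d-1}$.*

2) *If $\theta>d+s$, then $J^-(\Delta+\theta[\mathfrak m])\subset\mathfrak m^{s+1}+J(\Delta)$.*

*Proof.* We work at $x$. Let $\mathfrak q$ be generated by $d$ general linear combinations of local coordinates. Then $\mathfrak q\mathcal O_W$ is a reduction of $\mathfrak m\mathcal O_W$, so these $d$ functions generate $\mathcal O_E(-Z)$. For $j\ge d$ we obtain an exact Koszul complex
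$$0\to\mathcal O_E(N-(j-d)Z)\to\dots\to\mathcal O_E(N-(j-1)Z)^{\oplus d}\to\mathcal O_E(N-jZ)\to0.$$
By (1.3) it stays exact under $\pi_*$. Setting $S_j=\pi_*\mathcal O_E(N-jZ)\subset S$, we get $S_j=\mathfrak qS_{j-1}$ for $j\ge d$.

In particular $\mathfrak m^dS\subset S_d\subset\mathfrak qS$. So $S/\mathfrak qS$ is generated by $r$ elements over $\mathcal O/(\mathfrak q+\mathfrak m^d)$, a ring of length $\binom{n-1}{d-1}$. Since
$$\operatorname{rank}(S)\cdot\operatorname{mult}_xW=e(\mathfrak q,S)\le\operatorname{length}(S/\mathfrak qS),$$
we obtain 1).

For 2), note that $J^-(\Delta+\theta[\mathfrak m])\subset\pi_*\mathcal O_Y(N-(d+s)Z)$. The image of the latter in $S$ lies in $S_{d+s}\subset\mathfrak q^{s+1}S$. ∎

## §2. Main Result

(2.1) In this section $L$ is an ample $\mathbb Q$-divisor with $L^{\dim W}W\ge1$ for every irreducible subvariety $W$ through $x$, including $M$ itself. Let $A$ be a line bundle such that $A-K-tL$ is nef. Fix $s\ge1$ and a trivialization of $A$ near $x$. Let $T$ be the image of $H^0(M,A)$ in $\mathcal O/\mathfrak m^{s+1}$.

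Put
$$g=\binom{n+s-1}{s},\qquad\rho_d=\Big(g\binom{n-1}{d-1}\Big)^{1/d}\quad(1\le d<n),\qquad\rho_n=1.$$
For $d<n$, the number $\rho_d$ is the geometric mean of the first $d$ terms of the decreasing sequence $g,\frac{n-1}1,\frac{n-2}2,\dots$. Hence $g=\rho_1\ge\rho_2\ge\dots\ge\rho_n$.

In (2.2)–(2.6) we assume
$$\dim T<\binom{s+2}{2},$$
and deduce an upper bound for $t$.

(2.2) For an ideal $J$, let $\Lambda(J)$ be the space of linear forms on $\mathcal O/\mathfrak m^{s+1}$ vanishing on $T$ and on the image of $J$. We call $J$ *large* if $\Lambda(J)=0$. The unit ideal is large, and $\mathfrak m^{s+1}$ is not. If $J$ is large, then $\dim\mathcal O/(J+\mathfrak m^{s+1})\le\dim T$. So by (1.2), *a large ideal is generated at $x$ by $g$ elements.*

A simple divisor $\Delta\equiv cL$ is *critical* if $J^-(\Delta)$ is large and $J(\Delta)$ is not. In this case $S_x\ne0$, so the center $W$ contains $x$. We put $\Lambda(\Delta)=\Lambda(J(\Delta))\neq0$ and
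$$b=\inf\{\theta>0\mid\text{every element of }\Lambda(\Delta)\text{ vanishes on }J^-(\Delta+\theta[\mathfrak m])\}.$$
This number plays the role of Helmke's local discrepancy.

The blow-up of $x$ shows that $J^-(\Delta+\theta[\mathfrak m])\subset\mathfrak m^{s+1}$ when $\operatorname{mult}_x\Delta+\theta>n+s$. Since $J^-(\Delta)$ is large, we get
$$0\le b\le n+s-\operatorname{mult}_x\Delta.\tag{1}$$
If $d=\dim W\ge1$, then (1.5) gives
$$b\le d+s,\qquad(\operatorname{mult}_xW)^{1/d}\le\rho_d.\tag{2}$$

Finally, if $\Delta^*\equiv c^*L$ is any effective divisor with $J^-(\Delta^*)$ large and $J(\Delta^*)$ not large, then one of the divisors obtained from it by (1.4) is critical.

(2.3) *Claim. For every $\epsilon>0$ there is a critical divisor with $c+b<n+s+\epsilon$.*

*Proof.* Since $L^n\ge1$, Riemann–Roch gives an effective $\Delta_0\equiv c_0L$ with $\operatorname{mult}_x\Delta_0>n+s$ and $c_0<n+s+\epsilon/2$. Then $J(\Delta_0)\subset\mathfrak m^{s+1}$.

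Let $\tau\in(0,1]$ be the least number such that $J(\tau\Delta_0)$ is not large. It is a jumping number, hence rational. Apply (1.4) to $\tau\Delta_0$ with a sufficiently small error, and use (1). ∎

(2.4) *Claim. If a critical divisor has center $\{x\}$, then $c\ge t$.*

*Proof.* Suppose $c<t$. By b), the map $H^0(A\otimes J^-(\Delta))\to H^0(A\otimes S)=S_x$ is surjective. So every germ in $J^-(\Delta)$ is the sum of a global section of $A$ and a germ in $J(\Delta)$. Thus $\Lambda(\Delta)$ vanishes on $J^-(\Delta)$, which is impossible because this ideal is large. ∎

(2.5) **Proposition.** *Let $\Delta$ be critical, with $d=\dim W\ge1$ and $\mu=\operatorname{mult}_xW$. For every $\delta>0$ there is a critical divisor $\Delta'$ whose invariants satisfy*
$$W'\subsetneq W,\qquad b'<b+\delta,\qquad c'+\mu^{1/d}b'<c+\mu^{1/d}b+\delta.$$

*Proof.* Take rational numbers $\rho>\mu^{1/d}$ and $\theta>\theta_1>\theta_0>b$, with $\rho$ close to $\mu^{1/d}$ and $\theta$ close to $b$. Let $I_W$ be the ideal sheaf of $W$.

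(2.5.1) Let $k$ be a large and divisible integer, and put $r=k\theta$. As $k$ grows,
$$h^0(W,r\rho L)\sim(r\rho)^d(L^dW)/d!,\qquad\operatorname{length}\mathcal O_W/\mathfrak m^r\mathcal O_W\sim\mu r^d/d!.$$
So by Serre vanishing there is $f\in H^0(M,r\rho L)$ which is not identically zero on $W$ and lies in
$$\mathfrak c=\mathfrak m^r+I_W.$$
We may also assume that $I_W\otimes\mathcal O_M(r\rho L)$ is spanned and that $J(\Delta+\frac1k[I_W])=J(\Delta)$.

We now fix $k$. The ideal $\mathfrak a=(f)+I_W$ is the base ideal of a subsystem of $|r\rho L|$, and its zero set is a proper subset of $W$. For a small rational $\epsilon>0$ and $0\le\tau\le1$, put
$$\Phi_\tau=(1-\epsilon)\Delta+\tfrac\tau k[\mathfrak a].$$
We take $\epsilon$ so small that $J((1-2\epsilon)\Delta)=J^-(\Delta)$.

(2.5.2) *For $\epsilon$ small enough, $\Lambda(\Delta)$ vanishes on $J^-(\Phi_\tau+(1-\tau)\theta[\mathfrak m])$ for every $\tau\in[0,1]$.*

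Both $\mathfrak a$ and $\mathfrak m^r$ lie in $\mathfrak c$. Hence $\Phi_\tau+(1-\tau)\theta[\mathfrak m]\ge(1-\epsilon)\Delta+\frac\theta r[\mathfrak c]$. By d), the ideal in question is therefore contained in
$$J\Big((1-2\epsilon)\Delta+\tfrac{\theta_1}r[\mathfrak c]\Big)=\sum_{\alpha+r\beta=\theta_1}J\big((1-2\epsilon)\Delta+\alpha[\mathfrak m]+\beta[I_W]\big).$$

A term with $\alpha\ge\theta_0$ lies in $J((1-2\epsilon)(\Delta+\theta_0[\mathfrak m]))$. For small $\epsilon$ this is $J^-(\Delta+\theta_0[\mathfrak m])$, on which $\Lambda(\Delta)$ vanishes since $\theta_0>b$.

In any other term $\beta>\beta_0:=(\theta_1-\theta_0)/r$. A germ $\varphi$ in such a term lies in $J^-(\Delta)$. If $2\epsilon\operatorname{ord}_E\Delta<\beta_0$, it also satisfies
$$\operatorname{ord}_E\varphi+a(E)>(1-2\epsilon)\operatorname{ord}_E\Delta+\beta_0>\operatorname{ord}_E\Delta.$$
Since $\Delta$ is simple, $\varphi\in J(\Delta)$. So $\Lambda(\Delta)$ vanishes on these terms too.

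(2.5.3) The ideal $J(\Phi_0)=J^-(\Delta)$ is large, and $J(\Phi_1)$ is not, by (2.5.2). Let $\tau\in(0,1]$ be the least number such that $J(\Phi_\tau)$ is not large. It is rational.

Take a general member $G$ of the system with base ideal $\mathfrak a$, and put $\Delta^*=(1-\epsilon)\Delta+\frac\tau kG$. Then $\Delta^*\ge\Phi_\tau$, and by c) the two have the same $J$ and the same $J^-$. Let $\Delta'$ be a critical divisor obtained from $\Delta^*$ by (1.4), with a small error $\epsilon'$. Then
$$c'<c+\tau\theta\rho+\epsilon'.$$

Outside the zero set of $\mathfrak a$, both $J^-(\Phi_\tau)$ and $J(\Phi_\tau)$ coincide with $J^-(\Delta)$. The sheaf $J^-(\Delta')/J(\Delta')$ has support $W'$ and is a subquotient of $J^-(\Phi_\tau)/J(\Phi_\tau)$. Hence $W'\subsetneq W$.

Since $\mathfrak a\supset I_W$, we have
$$J(\Delta')\supset J(\Phi_\tau)\supset J(\Delta+\tfrac1k[I_W])=J(\Delta).$$
Therefore $\Lambda(\Delta')\subset\Lambda(\Delta)$. For small $\epsilon'$, $(*)$ gives
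$$J^-(\Delta'+(1-\tau)\theta[\mathfrak m])\subset J^-(\Phi_\tau+(1-\tau)\theta[\mathfrak m]).$$
By (2.5.2) we conclude that $b'\le(1-\tau)\theta$.

Thus $b'\le\theta$ and $c'+\rho b'<c+\rho\theta+\epsilon'$. These imply the required inequalities. ∎

(2.6) Define a non-increasing step function on $[0,n+s]$ by $\rho(y)=\rho_1$ for $y\le s+1$, and $\rho(y)=\rho_d$ for $d+s-1<y\le d+s$. Put $P(b)=\int_0^b\rho(y)\,dy$ and
$$t(n,s)=P(n+s)=sg+\rho_1+\dots+\rho_n.$$

*Claim. $t\le t(n,s)$.*

*Proof.* Suppose $t>t(n,s)$. Since $\rho(y)\ge1$, (2.3) gives a critical divisor with $c+P(b)<t$. Among all such divisors take one with $d=\dim W$ minimal. By (2.4), $d\ge1$.

Apply (2.5). By (2) we have $\rho(y)\ge\rho_d\ge\mu^{1/d}$ on $[0,b]$. So if $b'\le b$, then
$$c'+P(b')<c+\mu^{1/d}(b-b')+P(b')+\delta\le c+P(b)+\delta.$$
If $b'>b$, then $c'<c+\delta$ and $P(b')\le P(b)+g\delta$. In both cases $c'+P(b')<t$ for small $\delta$, contradicting the choice of $d$. ∎

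We have proved the following.

(2.7) **Theorem.** *Let $x$ be a point of a smooth projective variety $M$ of dimension $n\ge2$, and let $s\ge1$. Let $L$ be an ample $\mathbb Q$-divisor with $L^{\dim W}W\ge1$ for every irreducible subvariety $W\ni x$. Let $A$ be a line bundle such that $A-K-tL$ is nef for some $t>t(n,s)$. Then the map*
$$H^0(M,A)\longrightarrow A\otimes\mathcal O/\mathfrak m^{s+1}$$
*has rank at least $\binom{s+2}2$.*

(2.8) **Theorem.** *If $n=3$ and $s=1$, the conclusion of (2.7) holds for $t\ge6$.*

*Proof.* Assume $\dim T\le2$, so that (2.2)–(2.5) apply with $g=3$.

(2.8.1) *There is a critical divisor whose center is a curve and which satisfies $c+\sqrt2\,b<4.83$.*

Start with a critical divisor such that $c+b<4+\epsilon$. By (2.4) its center is not a point. If the center is a curve, then $b\le2$ by (2), so $c+\sqrt2\,b<2+2\sqrt2+\epsilon<4.83$.

Suppose the center is a surface of multiplicity $\mu$ at $x$. Its coefficient in $\Delta$ is a positive integer, so $0\le b\le4-\mu$ by (1). Then (2.5) gives a critical divisor with $\dim W'\le1$ and
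$$c'+\sqrt\mu\,b'<4+(\sqrt\mu-1)(4-\mu)+2\epsilon.$$
For $\mu=1$ we are back in the preceding case. For $\mu=2,3,4$ the right side is at most $2+2\sqrt2+2\epsilon$, and $W'$ is a curve by (2.4).

(2.8.2) Take such a divisor, and let $\mu$ now be the multiplicity of its center at $x$. By (2), $\mu\le3$. By (2.5) and (2.4), $c+\mu b\ge6$. Comparing with (2.8.1), we find $\mu\ge2$ and
$$(3-\sqrt2)\,c<3\cdot4.83-6\sqrt2,$$
so $c<4$. Since $\mu\ge2$, (1.5) shows that $S_x$ is not cyclic. Hence $J^-:=J^-(\Delta)\subset\mathfrak m$.

Put $e=\dim S/\mathfrak mS$, so $2\le e\le3$. The linear forms on $\mathcal O/\mathfrak m^2$ vanishing on $T$ form a space of dimension at least two. Since $J^-$ is large and $\mathfrak mJ^-\subset\mathfrak m^2$, this space embeds in $(J^-/\mathfrak mJ^-)^*$, which has dimension at most three. Its intersection with the subspace $(S/\mathfrak mS)^*$ is $\Lambda(\Delta)$. Thus $\dim\Lambda(\Delta)\ge e-1$.

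By b), every section of $A\otimes S$ lifts to a section of $A\otimes J^-$, and so is annihilated by $\Lambda(\Delta)$. Therefore
$$H^0(A\otimes S)\to S/\mathfrak mS\quad\text{has rank at most one.}$$

(2.8.3) Let $E\xrightarrow{h}C\to W$ be the Stein factorization. Then $C$ is a smooth curve, and $S$ is the direct image of the vector bundle $\mathcal F=h_*\mathcal O_E(N)$. Write $\mathfrak m\mathcal O_C=\mathcal O_C(-Q)$. Then $S/\mathfrak mS=\mathcal F|_Q$ and $e=\operatorname{rank}\mathcal F\cdot\deg Q$.

Choose an effective divisor $Q'\le Q$ of degree $\min(2,\deg Q)$. Since $e\ge2$, we have $\dim\mathcal F|_{Q'}\ge2$. By adjunction,
$$(N+\pi^*A)|_E-h^*Q'\equiv K_E+\{\pi^*\Delta\}|_E+h^*\big((A-K-cL)|_C-Q'\big),$$
where $\{\ \}$ denotes the fractional part. The divisor on $C$ on the right has degree at least $(t-c)-2>0$.

By e), $H^1(C,A\otimes\mathcal F(-Q'))=0$. So $H^0(A\otimes S)$ maps onto the quotient $\mathcal F|_{Q'}$ of $S/\mathfrak mS$. This contradicts (2.8.2). ∎

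(2.9) *Proof of Theorem* (0.7). An ample line bundle satisfies the degree conditions of (2.7) at every point. Since $\rho_d\le g$, we have $t(n,s)\le(n+s)g$. This gives 3).

Let $s=1$, so that $g=n$. We have $d^d\le3^d(d-1)!$ for all $d\ge1$. Indeed, this is checked directly for $d\le5$, and it follows by induction for larger $d$ because $(1+1/d)^{d+1}<3$ for $d\ge5$. Hence $\rho_d^d\le n^d/(d-1)!\le(3n/d)^d$, and
$$t(n,1)\le2n+1+3n\sum_{d=2}^{n-1}\frac1d\le2n+1+3n\log(n-1)\le n(3\log n+2).$$

If $\dim T\ge3$, then $T\cap(\mathfrak m/\mathfrak m^2)$ has dimension at least two. So two sections vanish at $x$ with independent differentials. Since $K+tL$ is spanned by (0.3), assertion 1) follows from (2.7) and assertion 2) from (2.8). ∎

(2.10) *Example.* For a third direction, the multiplicity of the support of the relevant jump is unbounded. On $\mathbb C^3$ with coordinates $z_1,z_2,y$, and for $p\ge2$, put
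$$\Delta=\{y=z_1^p\}+\{y=z_2^p\}+\tfrac1p\{y=0\}.$$
Under the covering $w_i=z_i^p$, the pair $(\mathbb C^3,\Delta)$ is the crepant pull-back of the arrangement of planes
$$\{y=w_1\}+\{y=w_2\}+\tfrac1p\{y=0\}+(1-\tfrac1p)\big(\{w_1=0\}+\{w_2=0\}\big).$$

After subtracting $\{y=0\}$, this arrangement has multiplicity at most $2$ along every line and $3-1/p$ at the origin. Hence $y\in J^-(\Delta)$.

The arrangement itself has multiplicity $2$ along the lines $y=w_1=w_2$ and $y=w_i=0$. So $J(\Delta)$ vanishes on the two $z$-axes and on the $p$ curves $y=z_1^p=z_2^p$.

Give $z_1,z_2,y$ the weights $1,1,p$. The part of weight $p$ of an element of $J(\Delta)$ has the form $ay-\varphi(z_1,z_2)$. Here $\varphi$ contains neither $z_1^p$ nor $z_2^p$, and $\varphi(\zeta,1)=a$ whenever $\zeta^p=1$. Summing over $\zeta$ gives $a=0$.

Thus, for $T=\langle1,z_1,z_2\rangle$, the ideal $J^-(\Delta)$ is large and $J(\Delta)$ is not, while the support of their quotient contains $p$ curves through the origin. This is not a counterexample to Conjecture B, but it shows that the remaining direction needs an idea beyond counting generators.
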